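\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\poly}{poly}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Bridge}{\textsc{Bridge}}

\title{The indifferentiability of Feistel networks\\ beyond the birthday bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponent of security that Feistel networks with a bounded number of rounds can achieve when their round functions are public. For every $\varepsilon>0$, we show that the network with $O(\varepsilon^{-5})$ independent random round functions on $n$ bits is indifferentiable from a random permutation against $q\le 2^{(1-\varepsilon)n}$ queries, with a simulator that makes $O_\varepsilon(nq)$ queries. No bounded number of rounds withstands $2^{(1+\varepsilon)n}$ queries. Earlier proofs reach about $2^{n/8}$ queries, with simulators that make $O(q^4)$. As a consequence, the keyed network turns a random oracle into an ideal cipher with the same level of security. The proof combines a count of the partial evaluations that an adaptive algorithm can assemble with a contraction estimate for the conditional law of a single evaluation.
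\end{abstract}

\section{Introduction}

Let $V=\{0,1\}^n$ and $N=2^n$. Given functions $F=(F_1,\dots,F_r)$ from $V$ to $V$, the \emph{$r$-round Feistel network} $\Psi^F$ is the permutation of $V^2$ that sends $(x_0,x_1)$ to $(x_r,x_{r+1})$, where
\begin{equation*}
x_{i+1}=x_{i-1}\oplus F_i(x_i)\qquad(1\le i\le r).
\end{equation*}
Suppose that the $F_i$ are independent and uniformly random. How many queries does it take to tell $\Psi^F$ from a uniformly random permutation $P$ of $V^2$? Throughout, a permutation may be queried in both directions.

When the round functions are secret, the answer is well understood. Luby and Rackoff \cite{LR} proved that four rounds withstand $o(N^{1/2})$ queries. This threshold is called the \emph{birthday bound}, since it is the point at which two evaluations begin to meet at an input of some $F_i$. Maurer and Pietrzak \cite{MP}, Patarin \cite{Pat03}, and Hoang and Rogaway \cite{HR} showed that more rounds give security against $N^{1-\varepsilon}$ queries, for every fixed $\varepsilon>0$.

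When the round functions are public, the appropriate notion is \emph{indifferentiability}, due to Maurer, Renner and Holenstein \cite{MRH}. A \emph{distinguisher} $D$ is a computationally unbounded algorithm with two oracles. In the \emph{real world} the oracles are $\Psi^F$ and $F$. In the \emph{ideal world} they are $P$ and a \emph{simulator} $S^P$. The simulator is a randomized algorithm with memory that answers the queries meant for $F$. It may query $P$, but it does not see the queries that $D$ makes to $P$. The \emph{advantage} of $D$ is
\begin{equation*}
\left|\Pr\bigl[D^{\Psi^F,F}=1\bigr]-\Pr\bigl[D^{P,S^P}=1\bigr]\right| ,
\end{equation*}
and one seeks an efficient simulator that makes it small for every $D$.

The interest of this problem comes from the relation between two standard idealized models in cryptography. Coron, Dodis, Malinaud and Puniya \cite{CDMP} built a random oracle from an ideal cipher. Indifferentiability of the Feistel network gives the converse.

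Coron, Patarin and Seurin \cite{CPS} showed that five rounds are not enough, and proposed a simulator for six. Holenstein, K\"unzler and Tessaro \cite{HKT} found an attack on that simulator and proved that fourteen rounds suffice (see also \cite{CHKPST}). Dachman-Soled, Katz and Thiruvengadam \cite{DKT} and Dai and Steinberger \cite{DS10} reduced the number of rounds to ten, and Dai and Steinberger \cite{DS8} then reduced it to eight. Against $q$ queries, the simulators of \cite{DS10,DS8} make $O(q^4)$ queries and limit the advantage to
\begin{equation*}
O(q^8/N).
\end{equation*}
To our knowledge this is the best bound in the literature for any number of rounds. It says nothing beyond $q=N^{1/8}$, so it has been open whether the public network reaches even the birthday bound.

Security against $N^{1-\varepsilon}$ queries is known for a different task. Maurer and Tessaro \cite{MT} achieve it for extending the domain of a public random \emph{function}. Their functions can be used as round functions of a very wide network, but the security level then remains a small power of the size of the half-block space.

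\subsection{Our results}

We prove that public round functions allow the same exponent as secret ones.

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ such that the following holds for every $0<\varepsilon<1$, every fixed $r\ge C\varepsilon^{-5}$ and all sufficiently large $n$. There is a simulator $S$ such that, for all $1\le q\le N^{1-\varepsilon}$, every distinguisher that makes at most $q$ queries has advantage at most $N^{-6}$. Moreover, except with probability $N^{-6}$, the simulator makes at most $26rnq$ queries to $P$ and runs in time $q^2\poly(n)$.
\end{theorem}

An \emph{ideal cipher} with key set $\mathcal K$ is a family of independent uniformly random permutations of $V^2$, indexed by $\mathcal K$. The \emph{keyed} network uses the round functions $F(\kappa,i,\cdot)$ for the key $\kappa$, where $F$ is a random oracle.

\begin{corollary}
\label{cor:cipher}
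Let $\varepsilon,r,n,q$ be as in Theorem \ref{thm:main}, and let $\mathcal K$ be any finite set. The keyed $r$-round network is indifferentiable from an ideal cipher with advantage at most $N^{-5}$ against $q$ queries. Except with probability $N^{-4}$, the simulator makes at most $26rnq$ queries.
\end{corollary}

Our strategy is to continue the ideal-world interaction until the simulator holds a complete tuple of round functions that explains everything the distinguisher has seen. We then show that this tuple is almost uniformly distributed. This gives the following coupling, from which Theorem \ref{thm:main} follows by fixing the coins of the distinguisher.

\begin{theorem}
\label{thm:coupling}
Let $\varepsilon,r,n,q$ be as in Theorem \ref{thm:main}, and let $S$ be the simulator of Section \ref{sec:simulator}. For every deterministic $D$ that makes at most $q$ queries, the ideal-world interaction can be coupled with a uniformly random $F$ so that, with probability at least $1-N^{-6}$, all the answers received by $D$ agree with $(\Psi^F,F)$ and $S$ obeys the stated bounds on queries and time.
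\end{theorem}

Some comments are in order.
\begin{enumerate}
\item The exponent is optimal. With $rN+1$ queries, a distinguisher can read all the round functions and test the permutation at one random point. There are $N^{rN}$ tuples $F$, and $P$ agrees with a given $\Psi^F$ on at least half of $V^2$ with probability at most $1/(N^2/2)!$. The advantage is therefore at least $1/2-o(1)$, whatever the simulator does.
\item The simulator does not depend on $q$ or on $D$. As in \cite{HKT}, its efficiency is guaranteed with overwhelming probability. If $q$ is known, stopping it when it exceeds its budget gives a worst-case guarantee.
\item The constant $C$ is large, and we make no attempt to optimize the number of rounds. Our argument gives nothing for the small values of $r$ treated in \cite{HKT,DKT,DS8}.
\end{enumerate}

Like its predecessors, starting with \cite{CPS}, our simulator detects partial evaluations of the network, called \emph{chains}, and completes them so that they agree with $P$. Two difficulties arise when $q$ is large.

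The first is that chains are also formed by accident. Already three rounds with $q$ known values each contain about $q^3/N$ chains, and completing a chain creates new values that may form further chains. We only complete chains that are very long. We show that an adaptive algorithm assembles $O(nq)$ of these, and that completing all of them creates no others. Counts of a related kind appear in the input-restricting functions of \cite{MT} and in the sum-capture theorem of \cite{CLLSS}.

The second is that earlier simulators complete a chain by setting the values of two prescribed consecutive rounds, which must still be undefined. Beyond the birthday bound, they often are not. We instead sample the whole missing half of the evaluation, essentially from its conditional law given its two ends. The normalizing constant of this law must be known to relative precision much better than $1/q$, and we obtain it by iterating a contraction. The contraction comes from the fact that two consecutive undefined values erase the past, which also underlies \cite{MP,HR}. The final comparison of the probabilities of complete runs is in the spirit of the randomness map of \cite{HKT} and of Patarin's H-coefficient technique \cite{Pat08}.

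Section \ref{sec:prelim} fixes the parameters and terminology. Section \ref{sec:enumeration} counts chains, and Section \ref{sec:completion} shows how to complete many of them at once. Section \ref{sec:simulator} defines the simulator and proves Theorem \ref{thm:coupling} and Corollary \ref{cor:cipher}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Parameters}

Fix $0<\varepsilon<1$ and define
\begin{equation*}
j=\lceil 40/\varepsilon\rceil,\qquad \ell=2j(j+2),\qquad k=2j(\ell+2),\qquad h=2j(k+2),\qquad u=j(h+1).
\end{equation*}
Fix $r\ge 2(2u+h)$. This lower bound is $O(\varepsilon^{-5})$. Let $1\le q\le N^{1-\varepsilon}$, and put
\begin{equation*}
Q=26rnq,\qquad s=\lfloor N^{1-\varepsilon/2}\rfloor,\qquad \delta=3N^{-8}.
\end{equation*}
We always take $n$ large in terms of $\varepsilon$ and $r$. In particular,
\begin{equation}
\label{eq:parameters}
Q+2q\le s\qquad\text{and}\qquad (2rs/N)^j\le N^{-\varepsilon j/4}\le N^{-10}.
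\end{equation}

\subsection{Tables and Chains}

Let $I=[a,b]\subseteq[1,r]$ be an interval of rounds. A \emph{table} $T$ on $I$ consists of a partial function $T_i$ from $V$ to $V$ for each $i\in I$. Its \emph{size} is $\max_i|\dom T_i|$. It is \emph{full} if every $T_i$ is defined on all of $V$.

A \emph{sequence} on $I$ is a tuple $x=(x_{a-1},\dots,x_{b+1})$ of elements of $V$. Its \emph{length} is $|I|$. For $a-1\le c\le b$, its \emph{state at cut $c$} is the pair $(x_c,x_{c+1})$. Its \emph{restriction} to $[a',b']\subseteq I$ is $(x_{a'-1},\dots,x_{b'+1})$, and we say that the restriction \emph{lies on} $x$.

A round $i\in I$ of $x$ is \emph{covered} by $T$ if $x_i\in\dom T_i$, and is \emph{fresh} otherwise. The sequence is \emph{consistent} with $T$ if $x_{i+1}=x_{i-1}\oplus T_i(x_i)$ in every covered round. To \emph{write} a consistent sequence into $T$ is to set $T_i(x_i)=x_{i-1}\oplus x_{i+1}$ in all its fresh rounds. A \emph{chain} of $T$ is a consistent sequence, on a subinterval of $I$, all of whose rounds are covered. A chain on the whole of $I$ is said to \emph{span} $I$. The spanning chains of a full table are called its \emph{paths}.

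The Feistel recursion can be solved in either direction, which gives the following.

\begin{observation}
\label{obs:unique}
Two chains of $T$ on the same interval that have the same state at some cut are equal. A full table has $N^2$ paths, one through each state at any given cut. If a full table $F$ extends $T$, then every chain of $T$ lies on exactly one path of $F$.
\end{observation}

Let $\cR$ be a set of chains of $T$ that span $I$. The pair $(T,\cR)$ is \emph{$g$-clean} if every chain of $T$ of length $g$ lies on a member of $\cR$. By Observation \ref{obs:unique}, a $k$-clean pair is also $h$-clean.

\subsection{Probabilistic Bounds}

\begin{lemma}
\label{lem:adapted}
Let $X_1,\dots,X_m\in\{0,1\}$ be adapted to a filtration, and let $p_t$ be the conditional probability that $X_t=1$ given the past.
\begin{enumerate}
\item[(a)] For $\lambda>0$, we have $\Pr\left[\sum_t X_t\ge 2\sum_t p_t+\lambda\right]\le e^{-\lambda}$.
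\item[(b)] If $p_t\le p$ always, then $\Pr\left[\sum_t X_t\ge j\right]\le (mp)^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditional mean of $e^{X_t}$ is $1+(e-1)p_t\le e^{2p_t}$. Hence $\exp(\sum_t X_t-2\sum_t p_t)$ has mean at most $1$, and (a) follows from Markov's inequality. For (b), each set of $j$ variables is identically $1$ with probability at most $p^j$.
\end{proof}

For a stochastic matrix $K$, let $\tau(K)$ be the largest total variation distance between two of its rows. We use the standard inequality
\begin{equation}
\label{eq:contraction}
\tau(KK')\le\tau(K)\,\tau(K'),
\end{equation}
which follows by coupling the two steps optimally, one after the other (see \cite[Section 4.4]{LP}).

\section{Enumeration of Chains}
\label{sec:enumeration}

Consider a deterministic algorithm that adaptively queries a uniformly random full table $F$ on $[1,r]$, at no more than $q$ points in each round. We may assume that it never repeats a query. Let $T$ be the table of the values it obtains. The aim of this section is Proposition \ref{prop:closure}, which says that $T$ can be made $k$-clean by writing at most $Q$ paths of $F$ into it.

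\subsection{Monotone Chains}

A chain $x$ of $T$ on $[a,b]$ is \emph{increasing} if $F_a(x_a),\dots,F_b(x_b)$ were queried in this order, and \emph{decreasing} if they were queried in the opposite order. In either case it is \emph{monotone}.

\begin{lemma}
\label{lem:monotone}
With probability at least $1-N^{-7}$, there are at most $Q$ monotone chains of length $j+2$.
\end{lemma}

\begin{proof}
For $a<i$, let $E(a,i)$ be the number of increasing chains on $[a,i]$. For $y\in V$, let $Y(a,i,y)$ be the number of these that have $x_{i+1}=y$.

Suppose the algorithm is about to query $F_i(v)$. Consider the increasing chains on $[a,i-1]$ that are already present and have $x_i=v$, and let $L(v)$ be the set of their coordinates $x_{i-1}$. These coordinates are distinct by Observation \ref{obs:unique}. The increasing chains on $[a,i]$ with $x_i=v$ are exactly the extensions of these chains. Summing over the queries in round $i$, we get
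\begin{equation*}
E(a,i)=\sum_v|L(v)|,\qquad Y(a,i,y)=\sum_v \mathbf 1\bigl[F_i(v)\oplus y\in L(v)\bigr].
\end{equation*}
Given the past, the indicator on the right has mean $|L(v)|/N$. By Lemma \ref{lem:adapted}(a),
\begin{equation}
\label{eq:popularity}
Y(a,i,y)\le 2E(a,i)/N+6n
\end{equation}
except with probability $e^{-6n}$. Since $2r^2Ne^{-6n}\le N^{-7}$, we may assume that \eqref{eq:popularity} holds for all $a,i,y$, and that its mirror image holds for decreasing chains.

An increasing chain on $[a,i+1]$ extends one on $[a,i]$ with $x_{i+1}\in\dom T_{i+1}$. This domain has at most $q$ elements, so
\begin{equation*}
E(a,i+1)\le (2q/N)E(a,i)+6nq .
\end{equation*}
We have $E(a,a+1)\le q^2$ and $2q/N\le 1/2$. Iterating $j$ times and using \eqref{eq:parameters} gives
\begin{equation*}
E(a,a+j+1)\le (2q/N)^jq^2+12nq\le 13nq .
\end{equation*}
Summing over $a$ and over the two directions proves the lemma.
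\end{proof}

\subsection{Chains Queried in an Arbitrary Order}

A chain with no long monotone part must have been discovered independently in many places. The next lemma shows that this happens to no chain at all.

\begin{lemma}
\label{lem:blind}
With probability at least $1-N^{-8}$, every chain of $T$ of length $\ell$ contains a monotone chain of length $j+2$.
\end{lemma}

\begin{proof}
Let $z$ be a path of $F$. Call a round $i\in[2,r-1]$ \emph{blind} for $z$ if the algorithm queries $F_i(z_i)$ at a time when it has queried neither $F_{i-1}(z_{i-1})$ nor $F_{i+1}(z_{i+1})$.

Choose $z$ uniformly among the paths of $F$. The pair $(F,z)$ can also be generated as follows. Choose $z\in V^{r+2}$ and a full table $\widetilde F$, uniformly and independently, and obtain $F$ from $\widetilde F$ by resetting the value at $z_i$ in round $i$ to $z_{i-1}\oplus z_{i+1}$, for every $i$.

Consider an observer who knows $\widetilde F$. After each query $F_i(v)$, the observer is told whether $v=z_i$, and if so is also told $z_{i-1}$ and $z_{i+1}$. This is enough to follow the algorithm. Everything the observer learns about $z$ is an equality or an inequality involving a single coordinate. Hence a coordinate $z_i$ that has not been disclosed is, given the observer's knowledge, uniform on the points not yet queried in round $i$.

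A query can make round $i$ blind only while $z_i$ is undisclosed. Each query therefore creates a blind round with conditional probability at most $1/(N-q)\le 2/N$. There are at most $rq$ queries, so by Lemma \ref{lem:adapted}(b) the path $z$ has $j$ or more blind rounds with probability at most $(2rq/N)^j\le N^{-10}$. Since $F$ has $N^2$ paths, with probability at least $1-N^{-8}$ each of them has at most $j-1$ blind rounds.

Assume this, and list the query times along a chain of length $\ell$. An interior local minimum of the list is a blind round for the path on which the chain lies. So the list has at most $j-1$ interior local minima, and consequently at most $j$ interior local maxima. It is thus covered by at most $2j$ monotone runs, one of which has length at least $\ell/(2j)=j+2$.
\end{proof}

\subsection{Chains Created by Completion}

We next show that writing a prescribed family of paths into a table does not lengthen the other chains by more than a bounded factor. The following lemma is stated for an arbitrary table, because we use it again in Section \ref{sec:completion}. A \emph{seed} is a cut together with a state at that cut.

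\begin{lemma}
\label{lem:seeds}
Fix a table $T$ of size at most $s$ on an interval $I=[a,b]\subseteq[1,r]$, a set of at most $s$ seeds, and an integer $g\ge1$. Let $F$ be a uniformly random full table on $I$ that extends $T$. Call the paths of $F$ through the seeds \emph{seed paths}, and let $T^+$ be obtained by writing them into $T$.

With probability at least $1-2N^{-8}$, the following holds. If a path of $F$ is not a seed path and has $2j(g+2)$ consecutive rounds covered by $T^+$, then it has $g$ consecutive rounds covered by $T$.
\end{lemma}

\begin{proof}
For a path $z$ and a round $i\in[a+1,b]$, let $O_i(z)$ consist of
\begin{itemize}
\item the elements of $\dom T_i$;
\item the coordinate $x_i$ of the path $x$ through each seed at cut $i-1$ or $i$;
\item the coordinate $x_i$ of the path $x$ through each seed at a cut $c\le i-2$, provided that $x_{i-1}\ne z_{i-1}$.
\end{itemize}
Then $|O_i(z)|\le 2s$. Say that $z$ has a \emph{forward collision} at $i$ if $z_{i-1}\notin\dom T_{i-1}$ and $z_i\in O_i(z)$. Define a \emph{backward collision} at $i\in[a,b-1]$ by reversing the order of the rounds. Thus it requires $z_{i+1}\notin\dom T_{i+1}$, and the third item concerns seeds at cuts $c\ge i+1$ with $x_{i+1}\ne z_{i+1}$.

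Fix the state of $z$ at cut $a-1$ and expose $F_a,F_{a+1},\dots$ in order. The functions before $F_{i-1}$ determine $z_{i-2}$, $z_{i-1}$ and all forward collisions before $i$. If we also expose $F_{i-1}$ away from $z_{i-1}$, then $O_i(z)$ is determined. When $z_{i-1}\notin\dom T_{i-1}$, the value $z_i=z_{i-2}\oplus F_{i-1}(z_{i-1})$ is still uniform. So a forward collision at $i$ has conditional probability at most $2s/N$.

By Lemma \ref{lem:adapted}(b) and a union bound over the $N^2$ initial states, some path has $j$ forward collisions with probability at most $N^2(2rs/N)^j\le N^{-8}$. The same holds for backward collisions. Assume that neither event occurs.

Let $z$ be a path that is not a seed path and has no $g$ consecutive rounds covered by $T$. We claim that any $g+2$ consecutive rounds of $z$ covered by $T^+$ contain a collision. Among the first $g$ of them there is a round $i$ not covered by $T$. If $T$ covers round $i+1$ or round $i+2$, then $z$ has a forward collision at the first of these that is covered.

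Otherwise $T$ covers none of $i,i+1,i+2$. Since $T^+$ covers round $i+1$, we have $z_{i+1}=x_{i+1}$ for a seed path $x$. The paths $z$ and $x$ share no state, so $x_i\ne z_i$ and $x_{i+2}\ne z_{i+2}$. Wherever the seed of $x$ is placed, this gives a forward or a backward collision at $i+1$, and the claim follows.

If $z$ had $2j(g+2)$ consecutive rounds covered by $T^+$, it would have collisions at $2j$ different rounds. At least $j$ of these would be of the same kind, a contradiction.
\end{proof}

We now return to the table $T$ produced by the algorithm.

\begin{proposition}
\label{prop:closure}
With probability at least $1-2N^{-7}$, there is a set $\cZ$ of at most $Q$ paths of $F$ such that $(T^+,\cZ)$ is $k$-clean, where $T^+$ is obtained by writing $\cZ$ into $T$.
\end{proposition}

\begin{proof}
The conclusions of Lemmas \ref{lem:monotone} and \ref{lem:blind} depend only on the ordered list of queries and answers. Condition on a list for which both hold. Then $F$ is a uniformly random extension of $T$.

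Take as seeds the first state of each monotone chain of length $j+2$, and let $\cZ$ be the set of seed paths. We have $|\cZ|\le Q$, and every path with $\ell$ consecutive rounds covered by $T$ belongs to $\cZ$. Apply Lemma \ref{lem:seeds} with $g=\ell$. As $k=2j(\ell+2)$, it shows that every path with $k$ consecutive rounds covered by $T^+$ belongs to $\cZ$. The total probability of failure is at most $N^{-7}+3N^{-8}\le 2N^{-7}$.
\end{proof}

\section{Completion of Chains}
\label{sec:completion}

In this section we work on an interval of $w$ rounds, with $2u+h\le w\le r$, which we relabel as $[1,w]$. Let $T$ be a table on it of size at most $s$, and let $\cR$ be a set of $m\le s$ spanning chains of $T$. Write $\Omega_c$ for the set of states at cut $c$ that are not states of members of $\cR$. By Observation \ref{obs:unique},
\begin{equation*}
|\Omega_c|=N^2-m .
\end{equation*}
Our task is to join a given state in $\Omega_0$ to a given state in $\Omega_w$ by a consistent sequence with nearly the right distribution.

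\subsection{Mixing of a Single Evaluation}

The \emph{forward walk} moves from the state $(x_{i-1},x_i)$ to the state $(x_i,x_{i+1})$. It takes $x_{i+1}=x_{i-1}\oplus T_i(x_i)$ if $x_i\in\dom T_i$, and draws $x_{i+1}$ uniformly otherwise. The \emph{backward walk} is defined symmetrically. Neither walk changes the table. Let $\varphi(x)$ be the number of fresh rounds of a consistent sequence $x$. Started from the appropriate end of $x$, either walk produces $x$ with probability $N^{-\varphi(x)}$.

The forward step in round $i$ is a doubly stochastic matrix from $\Omega_{i-1}$ to $\Omega_i$, and the backward step is its transpose. To see this, fix the value $v$ of $x_i$. If $v\in\dom T_i$, the step is a bijection from the states $(\cdot,v)$ to the states $(v,\cdot)$, and it matches up the states of members of $\cR$. If $v\notin\dom T_i$, none of these states belongs to a member of $\cR$, and all transitions between them have probability $1/N$.

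A sequence \emph{regenerates} at $i$ if its rounds $i$ and $i+1$ are both fresh.

\begin{lemma}
\label{lem:mixing}
Suppose that $(T,\cR)$ is $h$-clean, and let $0\le c\le c'\le w$ with $c'-c\ge u$. Run the forward walk from $\alpha\in\Omega_c$ to cut $c'$. It ends at any given $\omega\in\Omega_{c'}$ with probability
\begin{equation*}
K(\alpha,\omega)=\frac1{N^2-m}\pm N^{-10},
\end{equation*}
and the probability that it never regenerates is at most $N^{-10}$.
\end{lemma}

\begin{proof}
Consider the first $h+1$ rounds. The walk is deterministic until its first fresh round $i$. We have $i\le c+h$, since otherwise the walk would trace a chain of length $h$ that lies on no member of $\cR$. The coordinate $x_{i+1}$ is uniform, so the walk regenerates at $i$ with probability at least $1-s/N$.

At cut $i+1$, each state $(v,y)$ with $v\notin\dom T_{i+1}$ has probability $N^{-2}$. There are at least $N^2-sN$ such states, and each has mass at least $N^{-2}$ under the uniform law on $\Omega_{i+1}$. So the law of the walk at cut $i+1$ is within total variation distance $s/N$ of uniform. The steps are doubly stochastic, so this remains true at cut $c+h+1$.

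The same argument applies to every starting cut and state. Thus every block of $h+1$ rounds has a transition matrix with $\tau\le 2s/N$, and contains a regeneration with conditional probability at least $1-s/N$. There are $j$ disjoint blocks between $c$ and $c'$. By \eqref{eq:contraction} and \eqref{eq:parameters}, $\tau(K)\le(2s/N)^j\le N^{-10}$. The average of the rows of $K$ is uniform, which gives the first assertion. The probability of no regeneration is at most $(s/N)^j\le N^{-10}$.
\end{proof}

\subsection{Completing One Chain}

Given $\alpha\in\Omega_0$ and $\omega\in\Omega_w$, the procedure $\Bridge(\alpha,\omega)$ makes up to $8rn$ independent trials of the following form.
\begin{enumerate}
\item Choose $i\in[1,w-1]$ uniformly.
\item Run the forward walk from $\alpha$ through rounds $1,\dots,i-1$, obtaining $x_0,\dots,x_i$.
\item Run the backward walk from $\omega$ through rounds $w,\dots,i+2$, obtaining $x_{w+1},\dots,x_{i+1}$.
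\item Accept $x=(x_0,\dots,x_{w+1})$ if it regenerates at $i$ and at no smaller index.
\end{enumerate}
The procedure returns the first accepted sequence, and \emph{fails} if there is none. An accepted sequence is consistent with $T$, because the two rounds that were skipped are fresh.

\begin{lemma}
\label{lem:bridge}
Suppose that $(T,\cR)$ is $h$-clean.
\begin{enumerate}
\item[(a)] $\Bridge(\alpha,\omega)$ fails with probability at most $N^{-8}$.
\item[(b)] It returns any given consistent sequence $x$ with probability at most $(1+\delta)(N^2-m)N^{-\varphi(x)}$.
\item[(c)] Let $J$ be $[1,w-u]$ or $[u+1,w]$, and let $y$ be a consistent sequence on $J$. The procedure returns a sequence whose restriction to $J$ is $y$ with probability at most $(1+2\delta)N^{-\varphi(y)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta$ be the sum of $N^{-\varphi(x)}$ over all consistent sequences from $\alpha$ to $\omega$ that regenerate somewhere. By Lemma \ref{lem:mixing},
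\begin{equation*}
\beta\ge\frac1{N^2-m}-2N^{-10}\ge\frac{1-2N^{-8}}{N^2-m}.
\end{equation*}
Each such $x$ can be accepted for exactly one value of $i$, and the two walks then make $\varphi(x)-2$ random choices. So one trial accepts $x$ with probability $N^{2-\varphi(x)}/(w-1)$.

A trial therefore accepts with probability $N^2\beta/(w-1)\ge 1/r$, and all trials are rejected with probability at most $e^{-8n}\le N^{-8}$. This is (a). Given success, the output is $x$ with probability $N^{-\varphi(x)}/\beta$, which gives (b).

For (c), take $J=[1,w-u]$; the other case is symmetric. We may assume that $y$ starts at $\alpha$, so that its last state $\gamma$ is in $\Omega_{w-u}$. The sum of $N^{-\varphi(x)}$ over consistent extensions $x$ of $y$ that end at $\omega$ is $N^{-\varphi(y)}K(\gamma,\omega)$. By Lemma \ref{lem:mixing}, $(N^2-m)K(\gamma,\omega)\le 1+N^{-8}$. Summing (b) over these $x$ gives (c).
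\end{proof}

\subsection{Completing Many Chains}

Let $\alpha_1,\dots,\alpha_M\in\Omega_0$ be distinct, and let $\omega_1,\dots,\omega_M\in\Omega_w$ be distinct. To \emph{run a batch} on these pairs is to do the following for $t=1,\dots,M$: call $\Bridge(\alpha_t,\omega_t)$ with the current table, write its output into the table, and add the output to $\cR$. By distinctness, $\alpha_t$ and $\omega_t$ are still in $\Omega_0$ and $\Omega_w$ when their turn comes.

We say that the batch \emph{fails} if a call fails, or if the current pair $(T,\cR)$ ceases to be $h$-clean. The second alternative serves only the analysis and is never tested by the simulator.

\begin{proposition}
\label{prop:batch}
Suppose that $(T,\cR)$ is initially $k$-clean, that $T$ has size at most $s-M$, and that $|\cR|\le s-M$. Then the batch fails with probability at most $9MN^{-8}$.
\end{proposition}

\begin{proof}
In this proof $T$ and $\cR$ denote the initial objects. We bound the probability that the first failure occurs at step $t$. Lemma \ref{lem:bridge} applies to each call up to and including the $t$-th, and that call fails with probability at most $N^{-8}$.

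Suppose instead that the $t$-th call succeeds but leaves a chain of length $h$ that lies neither on a member of $\cR$ nor on one of the first $t$ outputs. Since $w\ge 2u+h$, this chain is inside $[1,w-u]$ or inside $[u+1,w]$. By symmetry it is enough to consider $J=[1,w-u]$. Whether such a chain exists inside $J$ is determined by the restrictions $y^1,\dots,y^t$ of the outputs to $J$.

Fix possible values of these restrictions, and let $\Phi$ be the total number of new values that they write into $T$. Apply Lemma \ref{lem:bridge}(c) at each step, conditionally on the entire past. The probability that the batch reaches step $t$ without failing and produces $y^1,\dots,y^t$ is at most
\begin{equation*}
(1+2\delta)^tN^{-\Phi}\le 2N^{-\Phi}.
\end{equation*}
On the other hand, let $F$ be a uniformly random full table on $J$ that extends $T|_J$. Then $N^{-\Phi}$ is exactly the probability that $y^1,\dots,y^t$ are the paths of $F$ starting at $\alpha_1,\dots,\alpha_t$.

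Apply Lemma \ref{lem:seeds} on $J$ with $g=k$, taking as seeds $\alpha_1,\dots,\alpha_t$ and the initial states of the members of $\cR$. As $(T,\cR)$ is $k$-clean, every path with $k$ consecutive rounds covered by $T$ is a seed path. Since $h=2j(k+2)$, the probability that $T^+$ has a chain of length $h$ on no seed path is at most $2N^{-8}$.

The offending chain therefore appears inside $J$ with probability at most $4N^{-8}$. Adding the two choices of $J$ and the failure of the call gives $9N^{-8}$ for each $t$.
\end{proof}

\section{The Simulator}
\label{sec:simulator}

\subsection{Definition and Invariants}

Divide the rounds into the halves $[1,\lfloor r/2\rfloor]$ and $[\lfloor r/2\rfloor+1,r]$. Each has at least $2u+h$ rounds. If $H$ is one half, then $H'$ denotes the other. A chain spanning a half has an \emph{inner} state, at cut $\lfloor r/2\rfloor$, and an \emph{outer} state, at cut $0$ or $r$.

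The simulator keeps a table $T$ on $[1,r]$ and a set $\cR$ of \emph{recorded} chains spanning $[1,r]$, both initially empty. Whenever it has to choose an order, it uses a fixed deterministic rule. It answers a query $F_i(v)$ as follows.
\begin{enumerate}
\item If $T_i(v)$ is undefined, draw it uniformly. Let $H$ be the half containing $i$.
\item As long as some chain of length $k$ inside $H$ does not lie on a chain spanning $H$, extend one such chain to both ends of $H$, drawing each missing value of $T$ uniformly.
\item Let $\cB$ be the set of chains that span $H$ and do not lie on recorded chains. If $\cB$ is empty, return $T_i(v)$.
\item Query $P$ at the outer state of each member of $\cB$ if $H$ is the first half, and query $P^{-1}$ there otherwise. The answer and the inner state form a pair of end states for $H'$. Run a batch on these pairs, using the restrictions of $T$ and $\cR$ to $H'$. Join each output to its member of $\cB$ and record the result. If a call to $\Bridge$ fails, abort.
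\item Replace $H$ by $H'$ and go to Step 2.
\end{enumerate}

Call a half \emph{clean} if the restrictions of $T$ and $\cR$ to it form a $k$-clean pair.

\begin{observation}
\label{obs:invariants}
Suppose that the simulator has received at most $q$ queries and has not aborted.
\begin{enumerate}
\item[(a)] No value of $T$ is ever changed, and every recorded chain $x$ has $P(x_0,x_1)=(x_r,x_{r+1})$.
\item[(b)] At Step 3, the half $H'$ is clean and $T|_{H'}$ has size at most $q+|\cR|$. Between queries, this holds for both halves.
\item[(c)] At each end of $H'$, the states used in Step 4 are distinct and are not states of previously recorded chains.
\end{enumerate}
\end{observation}

\begin{proof}
Part (a) is immediate from the definition.

For (b), note that Steps 1 and 2 write only in $H$, while Step 4 writes only in $H'$. After Step 2, every chain of length $k$ in $H$ lies on a chain spanning $H$. All such spanning chains lie on recorded ones by the time the simulator returns or reaches Step 5, so $H$ is clean at that time. The assertion about cleanness follows by induction. For the size, a value written outside Step 1 belongs to a chain that is recorded before the simulator next returns or changes halves.

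For (c), Observation \ref{obs:unique} shows that the members of $\cB$ share no state with each other or with a recorded chain. This settles the inner states. For the opposite end, use also (a) and the fact that $P$ is a permutation.
\end{proof}

\subsection{Extracting the Round Functions}

Fix a deterministic distinguisher $D$ that makes at most $q$ queries. We define an \emph{extended experiment} as follows. Run the ideal-world interaction, but interrupt it if
\begin{equation*}
|\cR|+|\cB|>Q
\end{equation*}
at some execution of Step 3. We call this an \emph{overflow}. If $D$ halts without an overflow, let $H$ be the first half. In either case, $|\cR|\le Q$ and $H'$ is clean. Now perform three more steps.
\begin{enumerate}
\item[(i)] Draw all the undefined values in $H$ uniformly.
\item[(ii)] Consider the pairs $(X,P(X))$ that $D$ has obtained from its own queries to $P$ or $P^{-1}$, and that are not the end states of recorded chains. For each one, take the chain spanning $H$ whose outer state is $X$ if $H$ is the first half, and $P(X)$ otherwise. Apply Step 4 with these chains in place of $\cB$.
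\item[(iii)] Draw all the undefined values in $H'$ uniformly.
\end{enumerate}
The chains in (ii) are distinct and lie on no recorded chain, so Observation \ref{obs:invariants}(c) holds for them too. If any batch fails in the sense of Section \ref{sec:completion}, we stop the experiment and say that it \emph{fails}. Otherwise it ends with a full table $F^*$.

\begin{lemma}
\label{lem:failure}
The extended experiment fails with probability at most $9N^{-7}$.
\end{lemma}

\begin{proof}
The batches have total size at most $Q+q$. By Observation \ref{obs:invariants} and \eqref{eq:parameters}, each satisfies the hypotheses of Proposition \ref{prop:batch}. Apply that proposition conditionally on $P$ and on everything that precedes the batch. The probability that some batch fails is at most $9(Q+q)N^{-8}\le 9N^{-7}$.
\end{proof}

For a full table $f$ on $[1,r]$, the \emph{passive run} on $f$ is the deterministic version of the extended experiment defined by three substitutions. The permutation $P$ is replaced by $\Psi^f$. Every uniform draw of a table value is replaced by the corresponding value of $f$. Every call to $\Bridge$ returns the part of the path of $f$ between the given states. A passive run is never stopped for failure. Until an overflow occurs, $D$ receives in this run exactly the answers of the real world $(\Psi^f,f)$.

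\begin{proposition}
\label{prop:extraction}
If the extended experiment does not fail and $F^*=f$, then it coincides with the passive run on $f$. Moreover, for every $f$,
\begin{equation*}
\Pr[\text{\rm no failure, and }F^*=f]\le(1+\delta)^sN^{-rN}.
\end{equation*}
\end{proposition}

\begin{proof}
Suppose there is no failure and $F^*=f$. Values are never changed, so every value written is a value of $f$, and every recorded chain is a path of $f$. By Step 4 and (ii), the pairs $(X,P(X))$ queried by $D$ or by the simulator are exactly the pairs of end states of the recorded chains. All answers from $P$ and $P^{-1}$ thus agree with $\Psi^f$. The first assertion follows by induction along the run.

The event in question therefore prescribes the outcome of every query to the permutation, every uniform draw and every call to $\Bridge$. We multiply the conditional probabilities of these outcomes in chronological order, revealing $P$ only as it is queried. We may assume that the relevant pair is $h$-clean before every call in the passive run, since otherwise the event is empty. Let $m\le s$ be the final number of recorded chains.
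\begin{itemize}
\item Exactly $m$ distinct pairs $(X,P(X))$ are revealed. Together they contribute $\prod_{t=0}^{m-1}(N^2-t)^{-1}$.
\item Each uniform draw contributes $N^{-1}$.
\item There is one call to $\Bridge$ with $|\cR|=t$ for each $t=0,\dots,m-1$. If its prescribed output writes $\varphi$ new values, it contributes at most $(1+\delta)(N^2-t)N^{-\varphi}$, by Lemma \ref{lem:bridge}(b).
\end{itemize}
The factors $N^2-t$ cancel. Each of the $rN$ values of $f$ is written exactly once, so the product is at most $(1+\delta)^mN^{-rN}$.
\end{proof}

This bound allows us to estimate the probability of an overflow in the real world, where Section \ref{sec:enumeration} applies.

\begin{lemma}
\label{lem:overflow}
For a uniformly random full table $F$, the passive run on $F$ overflows with probability at most $2N^{-7}$.
\end{lemma}

\begin{proof}
Run $D$ in the real world, answering each query to $\Psi^F$ or its inverse by evaluating the $r$ rounds. This is an algorithm that queries at most $q$ points in each round of $F$. With probability at least $1-2N^{-7}$, Proposition \ref{prop:closure} provides a $k$-clean pair $(T^+,\cZ)$ with $|\cZ|\le Q$, where $T^+$ contains every value queried by this algorithm.

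We claim that during the interaction in the passive run, the table of the simulator stays inside $T^+$, and every member of $\cR$ or $\cB$ lies on a path in $\cZ$. Step 1 writes a value queried by $D$, which is in $T^+$. Step 2 extends a chain of $T^+$ of length $k$. This chain lies on a path in $\cZ$, and all values of that path are in $T^+$. A member of $\cB$ has length at least $k$, so it also lies on a path in $\cZ$, and Step 4 writes the rest of that path. The claim follows by induction.

At Step 3, different members of $\cR\cup\cB$ lie on different paths. Hence $|\cR|+|\cB|\le Q$, and there is no overflow.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{thm:coupling}]
Let $\mathcal G$ be the event that the extended experiment neither fails nor overflows. We have $(1+\delta)^s\le 2$. By Proposition \ref{prop:extraction} and Lemma \ref{lem:overflow}, the probability that it overflows without failing is at most $4N^{-7}$. With Lemma \ref{lem:failure}, this gives $\Pr[\mathcal G]\ge 1-13N^{-7}$.

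On $\mathcal G$, the ideal-world interaction runs to its end, the simulator does not abort, and all answers agree with $(\Psi^{F^*},F^*)$. The simulator makes one query to the permutation for each recorded chain, so it makes at most $Q$ queries. Its table has size at most $q+Q$ throughout the interaction.

A chain of length at least $2$ through a newly written value is determined, on a given interval, by that value and one table entry in an adjacent round. So all the new chains that matter in Steps 2 and 3 can be found with $O_r(q+Q)$ look-ups per value written. Each call to $\Bridge$ uses $O_r(n)$ look-ups. The total time is therefore $q^2\poly(n)$.

It remains to replace $F^*$ by a uniform table. Let $\mathcal G'$ be the event that $\mathcal G$ holds and an independent coin with success probability $(1+\delta)^{-s}$ succeeds. By Proposition \ref{prop:extraction},
\begin{equation*}
\nu(f):=\Pr[\mathcal G'\text{ and }F^*=f]\le N^{-rN}
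\end{equation*}
for every $f$. Set $F=F^*$ on $\mathcal G'$. Otherwise, draw $F$ with probabilities proportional to $N^{-rN}-\nu(f)$. Then $F$ is uniform, and
\begin{equation*}
\Pr[\mathcal G']\ge(1-s\delta)(1-13N^{-7})\ge 1-16N^{-7}\ge 1-N^{-6}. \qedhere
\end{equation*}
\end{proof}

Under this coupling, $D$ gives the same output in the two worlds except with probability $N^{-6}$. Averaging over the coins of a randomized distinguisher proves Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:cipher}]
Use an independent copy of $S$ for each key. For $0\le t\le q$, consider the hybrid world in which the first $t$ distinct keys used by the distinguisher are served as in the ideal world, and the others as in the real world. Two consecutive hybrids differ in only one key. A distinguisher between them yields one for the unkeyed problem with at most $q$ queries, by simulating all other keys internally. The total advantage is thus at most $qN^{-6}\le N^{-5}$.

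For the query bound, fix $t,q'\in[1,q]$. In the ideal world, stop the interaction once $q'$ queries with the $t$-th key have been answered. By Theorem \ref{thm:main}, the copy serving this key has by then made at most $26rnq'$ queries, except with probability $N^{-6}$. Take a union bound over the at most $q^2\le N^2$ pairs $(t,q')$, and sum the resulting bounds over the keys.
\end{proof}

\end{document}
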